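# The Choquet–Deny theorem on compactly generated groups and disconnected Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the compactly generated locally compact groups, and the Lie groups with countably many components, on which the Choquet–Deny theorem holds. The answer is one criterion on conjugacy classes. It contains the known criteria for countable groups, for totally disconnected groups of polynomial growth and for connected Lie groups. For these two classes it answers a question of Bénard and Frisch. We also show that every compactly generated group of superpolynomial growth carries a fully supported non-Liouville measure, and that the two customary forms of the Choquet–Deny property are not equivalent.

## 1. Introduction

All groups are locally compact and second countable, and quotients are taken by closed normal subgroups. A Lie group may have countably many components, so countable discrete groups are Lie groups.

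Let $\mu$ be a probability measure on $G$, and let $G_\mu$ be the closed subgroup generated by its support. A *harmonic function* is a bounded continuous $h$ with $h(x)=\int h(xg)\,d\mu(g)$. The measure is *adapted* if $G_\mu=G$, and *Liouville* if all harmonic functions are constant.

As in [JR, BB], the group $G$ is **Choquet–Deny** if, for every $\mu$, every harmonic function satisfies $h(xg)=h(x)$ for all $x\in G$ and $g\in G_\mu$. We call $G$ *weakly Choquet–Deny* if every adapted measure is Liouville. This is the definition used in [BF].

Write $G^\circ$ for the identity component, and $B(G)$ for the normal subgroup of elements with relatively compact conjugacy class. The group is *distal* if $e$ is not in the closure of the conjugacy class of any $x\ne e$. A nontrivial discrete group is *ICC* if $B(G)=\{e\}$.

### Previous results

Three classifications are known.

1. A countable group is Choquet–Deny if and only if it has no ICC quotient. Sufficiency is due to Jaworski [J], and necessity to Frisch, Hartman, Tamuz and Vahidi Ferdowsi [FHTV].
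2. A compactly generated totally disconnected group *of polynomial growth* is Choquet–Deny if and only if it is distal. This is due to Jaworski and Raja [JR], who also treat totally disconnected generalized $\overline{FC}$-groups.
3. A *connected* Lie group is weakly Choquet–Deny if and only if $[G,G]\subset B(G)$. This recent theorem of Bénard and Frisch [BF] settles a question of Furstenberg recorded in [G].

Bénard and Frisch ask whether there is a common conjugacy-dynamical criterion for locally compact groups that recovers all three.

### New results

**Theorem 1.** *Let $G$ be compactly generated or a Lie group. Then $G$ is Choquet–Deny if and only if the following hold.*

- **(C1)** *Every nontrivial quotient $Q$ of $G$ has $B(Q)\neq\{e\}$.*
- **(C2)** *$G$ is distal.*
- **(C3)** *For every $g\in G$ there is $m\ge1$ such that $[g^m,x]\in B(G)$ for all $x\in G^\circ$.*

**Theorem 2.** *Any group that fails (C1) carries a non-Liouville measure with full support. A compactly generated group satisfies (C1) if and only if it has polynomial growth.*

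Jaworski and Raja describe the Choquet–Deny property as "formally" stronger than the weak one. It is strictly stronger.

**Theorem 3.** *There is a compactly generated metabelian Lie group that is weakly Choquet–Deny, but is neither distal nor Choquet–Deny.*

Theorem 1 specializes as follows.

- For discrete groups, (C2) and (C3) are automatic, and (C1) is the absence of ICC quotients.
- For connected Lie groups, (C3) says that $[G,G]\subset B(G)$, and it implies the other two conditions.
- For compactly generated totally disconnected groups, (C3) is automatic. Such a group is therefore Choquet–Deny exactly when it is distal and has polynomial growth. The structural hypothesis of [JR] becomes a conclusion.
- The group $\mathbb R^n\rtimes_T\mathbb Z$ is Choquet–Deny exactly when the eigenvalues of $T$ have modulus one, its Jordan blocks have size at most two, and blocks of size two occur only at roots of unity. Indeed, (C3) says that some $T^m-I$ takes values in the space of vectors with bounded orbit.

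We do not classify groups that are neither compactly generated nor Lie. Section 6 shows that they require a further condition.

### Method

One step of our proof uses an analogue of a linear map of Priola and Zabczyk [PZ]. They freeze the jump times of a Lévy-driven Ornstein–Uhlenbeck process, so that its endpoint becomes a linear function of the jumps,
$$l(y_1,\dots,y_m)=\sum_j e^{s_jA}By_j .$$
They show that $l$ is nondegenerate for sufficiently many distinct times, and then exploit the presence of jumps at arbitrarily small scales.

We perturb each step of a random walk by small jumps. To first order, the endpoint is governed by a map of the same form, with $e^{s_jA}$ replaced by the adjoint actions of the partial products. The nondegeneracy we need is different: $l$ must remember the *order* of the steps (Lemma 3.5). This can be arranged when (C3) fails. When (C3) holds, two jumps can be exchanged (Proposition 5.5). That exchange drives the proof of sufficiency.

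We also borrow the following ideas. The use of record times comes from [FHTV] and [EK]. Combining a fractal measure with simultaneous escape of conjugates is the strategy of [BF]. Here escape is obtained from minimal sets, without Lie theory. Section 5 uses the method of periods of Azencott, Guivarc'h and Raugi, in a form close to [BF].

## 2. Conventions and quoted results

Fix a proper right-invariant metric $d$ on $G$ and put $|x|=d(x,e)$. Then $d(x,y)=|xy^{-1}|$, $|x^{-1}|=|x|$ and $|xy|\le|x|+|y|$. The random walk is $X_n=g_1\cdots g_n$, where the $g_i$ are independent with law $\mu$.

The Choquet–Deny property passes to quotients, by lifting measures along a Borel section. It passes to open subgroups, by extending harmonic functions by zero. To prove it for $G$, it suffices to show that every $\mu$ is Liouville on $G_\mu$: apply this to $y\mapsto h(xy)$.

**(F1)** [C, Proposition 2.4 and Theorem 2.8]. The group $B(G)^\circ$ is closed. It has a compact connected subgroup, normal in $G$, with quotient a vector group. If $G$ is compactly generated, then $B(G)$ is closed.

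**(F2)** [L]. A compactly generated $G$ has polynomial growth if and only if it has closed normal subgroups $G=G_0\supset\dots\supset G_n=\{e\}$ with $G_i/G_{i+1}\subset B(G/G_{i+1})$. In that case its closed subgroups are compactly generated, and it has a compact normal subgroup with Lie quotient.

By Gromov's theorem, such a group is compactly presented. Hence, if it is a quotient $H/N$ of a compactly generated $H$, then $N$ is normally generated by a compact set [CH, §8.A].

**(F3)** Suppose $G$ is a Lie group, or is compactly generated of polynomial growth. If $G$ is not distal, there are $t$ and $x\ne e$ with $t^nxt^{-n}\to e$ [RS2, Lemma 3.2, Corollary 3.4 and Theorem 4.1]. A Lie group is distal if and only if all eigenvalues of all $\operatorname{Ad}g$ have modulus one [A, CG]. Distality passes to quotients by compact normal subgroups [RS1, Theorem 3.1].

**(F4)** Let a countable group have no ICC quotient. Then it is Choquet–Deny [J]. Its subgroups have no ICC quotient, and its finitely generated subgroups are virtually nilpotent [M].

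**Lemma 2.1.** *If every finitely generated subgroup of $\Lambda\le GL_n(\mathbb R)$ has bounded orbits, then $\Lambda$ preserves an inner product. This applies in particular when $\Lambda$ is a torsion group.*

*Proof.* Choose a finitely generated subgroup whose space of invariant symmetric forms has minimal dimension. This space contains an inner product, and by minimality all its elements are $\Lambda$-invariant. Finitely generated torsion linear groups are finite by Schur's theorem. ∎

## 3. Constructing harmonic functions

**Lemma 3.1.** *Suppose that, with probability at least $3/4$, the walk stays in a set $E$ for all $n\ge0$. If $a\notin\overline{EE^{-1}}$, then some harmonic function has $h(a)\neq h(e)$.*

*Proof.* We have $\delta:=d(aE,E)=d(a,EE^{-1})>0$. Put $\varphi=\min(1,d(\cdot,E)/\delta)$ and
$$h_N(x)=\frac1N\sum_{n<N}\mathbb E\,\varphi(xX_n).$$
By right invariance, the $h_N$ are $\delta^{-1}$-Lipschitz. A subsequence converges pointwise, and its limit $h$ is harmonic by dominated convergence. It satisfies $h(e)\le1/4$ and $h(a)\ge3/4$. ∎

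Contraction was identified as an obstruction in [JR]. We need it with no assumption on its speed.

**Lemma 3.2.** *If $t^nxt^{-n}\to e$ for some $x\ne e$, then $G$ is not Choquet–Deny.*

*Proof.* The centralizer $C$ of $t$ does not contain $x$. Choose a ball $V=\{v:|v|\le r\}$, $r>0$, such that the closed set $VCV$ does not contain $x$. Choose $0<m_1<m_2<\cdots$ with $|t^mxt^{-m}|\le r2^{-j}$ for all $m\ge m_j$.

Let $J$ be a random positive integer with $\mathbb P(J\ge j)=\min(1,c/\sqrt j)$, where $c\ge1$ and $\sum_j e^{-c\sqrt j}\le1/4$. Let $\varepsilon$ be independent of $J$ and uniform on $\{0,1\}$. Let $\mu$ be the law of $t^{m_J}x^\varepsilon$. Then $x\in G_\mu$.

With probability at least $3/4$, we have $\max_{i\le j}J_i\ge j$ for every $j$. On this event $S_j:=\sum_{i\le j}m_{J_i}\ge m_j$, so
$$X_n=\Big(\prod_{j=1}^n t^{S_j}x^{\varepsilon_j}t^{-S_j}\Big)t^{S_n}\in VC .$$
Apply Lemma 3.1 with $E=VC$ and $a=x$. ∎

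Call a word *simple* if no letter is repeated. The empty word is simple. A map $\sigma$ from an alphabet to $G$ extends multiplicatively to words.

**Proposition 3.3.** *Let $G_+\subset G$ be nonempty, open and closed, and let $D\subset G$. Assume the following.*

- **(S)** *For every finite alphabet $\mathcal A$, a dense set of maps $\sigma\in G_+^{\mathcal A}$ satisfies $\sigma(v)\sigma(v')^{-1}\in D$ for all simple words $v,v'$.*
- **(E)** *For every finite $F\subset D$, there is a sequence $s_n\to\infty$ in $G_+$ such that, for each $f\in F$, the sequence $s_nfs_n^{-1}$ tends to $e$ or to $\infty$.*

*Then there are a measure with support $G_+$, a harmonic function $h$, and $a\in G_+$ with $h(a)\neq h(e)$.*

*Proof.* **Step 1: random symbols.** Let the *level* $\kappa\in\{0,1,2,\dots\}$ satisfy
$$\mathbb P(\kappa=k\mid\kappa\ge k)=q_k=\begin{cases}(k+10)^{-1},&k\text{ odd},\\ (k+10)^{-2},&k\text{ even}.\end{cases}$$
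It is almost surely finite because $\sum q_k=\infty$. A *symbol* is $\xi=(\kappa;\eta_0,\eta_1,\dots)$, with independent coordinates and with the *label* $\eta_k$ uniform on $\{1,\dots,N_k\}$.

Take independent symbols $\xi_1,\xi_2,\dots$, and let $\tau_k$ be the first index at which the level exceeds $k$. Call the sequence *good* if, for every $k\ge0$, among the symbols before time $\tau_k$:

- level $k$ occurs at most once if $k$ is odd, and does not occur if $k$ is even;
- the labels $\eta_k$ are pairwise distinct.

The first requirement fails with probability $q_k^2$ for odd $k$, and $q_k$ for even $k$. Both equal $(k+10)^{-2}$. Choose $N_k$ so large that the second fails with probability at most $2^{-k-4}$. The sequence is then good with probability at least $1-\frac19-\frac18>\frac34$.

A *good word* is a finite initial segment of a good sequence. Its *height* is its largest level, and the empty word has height $-1$.

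Put $\mathcal A_k=\{0,\dots,k\}\times\prod_{j\le k}\{1,\dots,N_j\}$. A symbol of level at most $k$ has a truncation $[\xi]_k\in\mathcal A_k$. A good word of height at most $k$ truncates to a simple word on $\mathcal A_k$.

**Step 2: the measure.** We construct maps $\sigma_k:\mathcal A_k\to G_+$ and numbers $r_k>0$. The map $\sigma_k$ takes a single value $s_k$ on the letters of level $k$. Choose $s_0\in G_+\setminus\{e\}$ and rescale $d$ so that $|s_0|=3$.

Once $\sigma_k$ is defined, choose $r_k\le r_{k-1}/2$, with $r_0\le1$, so small that
$$d(\sigma(w),\sigma_k(w))\le2^{-k-4}\tag{1}$$
for every simple word $w$ on $\mathcal A_k$ and every map $\sigma$ that is within $r_k$ of $\sigma_k$ on each letter.

Let $k\ge1$, and let $\mathcal W$ be the finite set of simple words in the letters of $\mathcal A_k$ of level below $k$. Using (S), define $\sigma_k$ on these letters within $r_{k-1}/2$ of the values of $\sigma_{k-1}$ at their truncations, in such a way that
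$$F:=\{\sigma_k(v)\sigma_k(v')^{-1}:v,v'\in\mathcal W\}\subset D .$$
Put $M=\max_{v\in\mathcal W}|\sigma_k(v)|$.

If $k$ is odd, use (E) to choose $s_k\in G_+$ with $|s_k|\ge3M+7$, such that each $f\in F$ satisfies either
$$|s_kfs_k^{-1}|\ge2M+7\tag{2}$$
or
$$|\sigma_k(u)s_kfs_k^{-1}\sigma_k(u)^{-1}|\le2^{-k-3}\quad\text{for all }u\in\mathcal W.\tag{3}$$
For even $k\ge2$, let $s_k$ run through a sequence in $G_+$ that has every point of $G_+$ as a cluster point.

The limit $g(\xi)=\lim_k\sigma_k([\xi]_k)$ exists in $G_+$. It lies within $r_k$ of $\sigma_k([\xi]_k)$ for all $k\ge\kappa$. Let $\mu$ be its law. The closed ball of radius $r_k$ about $s_k$ has positive mass, so $\operatorname{supp}\mu=G_+$.

**Step 3: a gap in the distances.** For good words, put $\Delta(w,w')=d(g(w),g(w'))$. We claim that, for good words of height at most $k$,
$$\Delta(w,w')\notin\big(1-2^{-k-1},\;5+2^{-k-1}\big).\tag{4}$$
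For $k=-1$ we have $\Delta=0$, and the claim holds.

Assume (4) for $k-1$. We may suppose that $w$ has height exactly $k$, so $k$ is odd. Suppressing truncations, put $\Delta_k(w,w')=d(\sigma_k(w),\sigma_k(w'))$. By (1), $|\Delta-\Delta_k|\le2^{-k-3}$ on good words of height at most $k$.

Write $w=u\xi v$, where $\xi$ is the unique symbol of level $k$. Then $u$ is a good word of smaller height, and $u$ and $v$ truncate to words of $\mathcal W$.

If $w'$ has height below $k$, then $\Delta_k(w,w')\ge|s_k|-3M\ge7$, and (4) follows.

Otherwise write $w'=u'\xi'v'$ in the same way, and put $f=\sigma_k(v)\sigma_k(v')^{-1}\in F$. Then
$$\sigma_k(w)\sigma_k(w')^{-1}=\sigma_k(u)\,s_kfs_k^{-1}\,\sigma_k(u')^{-1}.$$
In case (2), again $\Delta_k(w,w')\ge7$. In case (3), we have $|\Delta_k(w,w')-\Delta_k(u,u')|\le2^{-k-3}$, so
$$|\Delta(w,w')-\Delta(u,u')|\le3\cdot2^{-k-3}<2^{-k-1}.$$
The induction hypothesis for $u,u'$ now gives (4).

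Let $E=\{g(w):w\text{ good}\}$. By (4), no $z\in EE^{-1}$ has $1<|z|<5$. Apply Lemma 3.1 with $a=s_0$. ∎

The next two lemmas supply (E) and (S).

**Lemma 3.4.** *Let $G$ be noncompact. Let $G_+=G$, or let $G_+=\{\chi>0\}$ for a nontrivial continuous homomorphism $\chi:G\to\mathbb Z$. Given $f_1,\dots,f_m\in G$, there is a sequence $s_n\to\infty$ in $G_+$ such that each $s_nf_is_n^{-1}$ tends to $\infty$ or to a point of $B(G)$.*

*Proof.* Let $\widehat G=G\cup\{\infty\}$ be the one-point compactification. Let $G$ act on the compact metrizable space
$$\widehat G^{\,m}\times\widehat G\times(\mathbb Z\cup\{\pm\infty\})$$
by conjugation, left translation and translation by $\chi$, respectively. If $G_+=G$, omit the last factor.

In the orbit closure of $(f_1,\dots,f_m;e;0)$, the points of the form $(\,\cdot\,;\infty;+\infty)$ make up a nonempty compact invariant set. Choose a minimal nonempty closed invariant subset of it.

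The projection of this subset to each of the first $m$ factors is minimal. It therefore equals $\{\infty\}$ or avoids the fixed point $\infty$. In the second case it is a compact conjugation-invariant subset of $G$, so it lies in $B(G)$. Choose $s_n$ so that $s_n\cdot(f_1,\dots,f_m;e;0)$ converges to a point of the minimal set. ∎

**Lemma 3.5 (small jumps record their order).** *Let $L=G/B$ be a Lie quotient, and write $\operatorname{Ad}$ for the action of $G$ on its Lie algebra $\mathfrak l$. Suppose one of the following holds.*

- (a) *$\ker\operatorname{Ad}$ is not open, and $G_+=G$.*
- (b) *A nontrivial continuous homomorphism $\chi:G\to\mathbb Z$ vanishes on $\ker\operatorname{Ad}$, and $G_+=\{\chi>0\}$.*

*Then (S) holds with $D=\{e\}\cup(G\setminus B)$.*

*Proof.* In both cases $\mathfrak l\neq0$. There are finitely many simple words on $\mathcal A$. It therefore suffices to show, for simple $v\ne v'$, that the closed set $\{\sigma:\sigma(v)\equiv\sigma(v')\bmod B\}$ has empty interior in $G_+^{\mathcal A}$.

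Suppose it contains a nonempty open set $O$. The image of $O$ in $L^{\mathcal A}$ is open. Fix $\sigma\in O$ and, working in $L$, replace each $\sigma(x)$ by $\exp(\varepsilon y_x)\sigma(x)$, where $y_x\in\mathfrak l$. For $v=x_1\cdots x_m$, the right-trivialized derivative of the product at $\varepsilon=0$ is the analogue of the Priola–Zabczyk map,
$$l_v(y)=\sum_{j=1}^m\operatorname{Ad}\big(\sigma(x_1\cdots x_{j-1})\big)\,y_{x_j}.$$
Our assumption gives $l_v=l_{v'}$.

The coefficients are invertible and no letter is repeated, so $v$ and $v'$ have the same letters. Let $u$ be their longest common prefix. Then $v=ux\cdots$ and $v'=uzx\cdots$ for a letter $x$ and a nonempty simple word $z$. Comparing the coefficients of $y_x$ gives $\operatorname{Ad}\sigma(z)=I$, for every $\sigma\in O$.

In case (a) this is impossible, since $\sigma(z)$ ranges over a nonempty open set. In case (b) it is impossible, since $\chi(\sigma(z))>0$. ∎

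## 4. Theorem 2 and necessity in Theorem 1

### Proof of Theorem 2

Let $Q=G/N$ be nontrivial with $B(Q)=\{e\}$. Then $Q$ is not compact. Apply Proposition 3.3 to $Q$ with $G_+=D=Q$. Condition (S) is trivial, and (E) follows from Lemma 3.4. This gives a non-Liouville measure with full support on $Q$. Lift it by a Borel section and convolve with a fully supported probability measure on $N$. The result is non-Liouville and has full support in $G$.

Now let $G$ be compactly generated. Polynomial growth passes to quotients, so it implies (C1) by (F2).

Conversely, suppose $G$ does not have polynomial growth. Let $\mathcal N$ be the set of closed normal subgroups with quotient not of polynomial growth. We show that the closure $N$ of the union of a chain $(N_\alpha)$ in $\mathcal N$ belongs to $\mathcal N$.

Suppose not. By (F2), $N$ is normally generated by a compact symmetric neighbourhood $C$ of $e$ in $N$. Let $S$ be a compact symmetric generating set of $G$. The sets $\operatorname{int}_N(C)N_\alpha$ form an increasing open cover of $N$. So, for some $\alpha$,
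$$C^2\cup\{scs^{-1}:s\in S,\ c\in C\}\subset CN_\alpha .$$
Then $CN_\alpha$ is a normal subgroup containing $C$, and so equals $N$. Thus $N/N_\alpha$ is compact and $G/N_\alpha$ has polynomial growth, a contradiction.

By Zorn's lemma, $G$ has a quotient $Q$, not of polynomial growth, all of whose proper quotients have polynomial growth. The subgroup $B(Q)$ is closed by (F1). If it were nontrivial, $Q/B(Q)$ would have a series as in (F2), and hence so would $Q$. Therefore $B(Q)=\{e\}$, and (C1) fails. ∎

### Necessity in Theorem 1

Let $G$ be Choquet–Deny. Theorem 2 gives (C1), and gives polynomial growth if $G$ is compactly generated. Then (F3) and Lemma 3.2 give (C2). It remains to prove (C3).

**Compactly generated groups.** Put $B=B(G)$. It is closed and contains every compact normal subgroup, so $L=G/B$ is a Lie group by (F2). The group $L$ is Choquet–Deny, and hence distal. Let $\operatorname{Ad}$ be the action of $G$ on its Lie algebra.

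It suffices to show that $\operatorname{Ad}(G)$ is finite. A power of each $g$ then centralizes $L^\circ$, which contains the image of $G^\circ$.

Suppose $\operatorname{Ad}(G)$ is infinite. If $\ker\operatorname{Ad}$ is not open, we are in case (a) of Lemma 3.5.

If $\ker\operatorname{Ad}$ is open, then $G/\ker\operatorname{Ad}$ is an infinite finitely generated group of polynomial growth. By Gromov's theorem, it has a finite-index subgroup that maps onto $\mathbb Z$. Replace $G$ by the preimage of that subgroup. This preserves the Choquet–Deny property, the equality $B=B(G)$ and the distality of $G/B$. We are now in case (b).

In either case, (S) holds with $D=\{e\}\cup(G\setminus B)$. Since $G/B$ is distal, conjugates of an element outside $B$ cannot converge to a point of $B$. So Lemma 3.4 gives (E). Proposition 3.3 now contradicts the Choquet–Deny property.

**Lie groups.** As $H$ increases through the compactly generated open subgroups of $G$, the closed connected groups $B(H)^\circ$ decrease. By dimension, they equal a fixed group $V$ for all sufficiently large $H$. This group is normal in $G$.

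By (F1), the quotient of $V$ by its maximal compact subgroup is a vector group. Every $H$ acts on this quotient with bounded orbits. Lemma 2.1 therefore gives $V\subset B(G)$.

Any $g\in G$ lies in a sufficiently large $H$, and $H$ satisfies (C3) by the previous case. So, for some $m$, the connected set $\{[g^m,x]:x\in G^\circ\}$ lies in $B(H)^\circ=V\subset B(G)$. ∎

## 5. Sufficiency in Theorem 1

### 5.1 Boundary maps and periods

In this subsection $\mu$ is adapted. To prove that $\mu$ is Liouville, it suffices to consider harmonic functions that are uniformly continuous for $d$. Indeed, the functions $x\mapsto\int\varphi(u)h(ux)\,du$ with $\varphi\in C_c(G)$ are of this kind, and they approximate $h$ pointwise.

A *boundary map* is a measurable function $Z$ of the increments, with values in a $G$-space, such that
$$Z(g_1,g_2,\dots)=g_1Z(g_2,g_3,\dots)\quad\text{almost surely}.$$
If a boundary map into a continuous Hausdorff $G$-space is almost surely constant, then its value is fixed by $G$, because $\mu$ is adapted.

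Let $h$ be harmonic and uniformly continuous. Let $G$ act on functions by $(g\cdot f)(x)=f(xg)$. The closure $Y$ of $G\cdot h$ under locally uniform convergence is compact and metrizable. By martingale convergence at a countable dense set of points, $X_n\cdot h$ converges almost surely in $Y$. The limit $Z_h$ is a boundary map, and $h=\mathbb EZ_h$. So $h$ is constant whenever $Z_h$ is almost surely constant.

**Lemma 5.1.** *Let $G$ act continuously on a compact metric space $(Y',\rho)$. Suppose the action is distal, meaning that $\delta(y,y'):=\inf_g\rho(gy,gy')>0$ for $y\ne y'$. Then every boundary map $Z$ into $Y'$ is almost surely constant.*

*Proof.* Obtain $Z^{(n)}$ from $Z$ by resampling the increments after time $n$. Since $Z$ is approximable in probability by functions of finitely many increments, $\rho(Z,Z^{(n)})\to0$ in probability.

On the other hand, $(Z,Z^{(n)})=(X_nZ',X_nZ'')$ for two independent copies $Z',Z''$ of $Z$. So $\rho(Z,Z^{(n)})\ge\delta(Z',Z'')$, and the law of the right side does not depend on $n$. Hence two independent copies of $Z$ agree almost surely. ∎

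The next lemma is close to [JR, Corollary 4.4].

**Lemma 5.2.** *Let $K$ be a compact normal subgroup such that the image of $\mu$ in $G/K$ is Liouville.*

- (a) *The map $Z_h$ almost surely takes values in a single $G$-invariant orbit $Ky$, and $G=K\operatorname{Stab}(y)$.*
- (b) *If $G$ is distal, then $\mu$ is Liouville.*

*Proof.* For $\varphi\in C(Y/K)$, the function $g\mapsto\mathbb E\varphi(gKZ_h)$ is harmonic on $G/K$, so it is constant. Its value at $X_n$ is $\mathbb E[\varphi(KZ_h)\mid g_1,\dots,g_n]$, which converges to $\varphi(KZ_h)$. Hence the boundary map $KZ_h$ is almost surely constant. This gives (a).

Through $k\mapsto ky$, the action of $\operatorname{Stab}(y)$ on $Ky$ is a factor of its conjugation action on $K$. By Ellis's theorem, factors of distal actions on compact spaces are distal. Since $K$ is compact, $G=K\operatorname{Stab}(y)$ also acts distally on $Ky$. Lemma 5.1 gives (b). ∎

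Let $\Sigma=\bigcup_{n\ge0}(\operatorname{supp}\mu)^n$ be the monoid generated by the support.

**Lemma 5.3.** *Let $A$ be a closed normal vector subgroup with a conjugation-invariant Euclidean norm. Let $h$ be harmonic and uniformly continuous. Then $h$ factors through $G/P$ for a closed subgroup $P\subset A$, normal in $G$, with the following property.*

*Let $w,w'$ be simple words in $m$ variables, and let $s\in\Sigma^m$. If $w'(r)w(r)^{-1}\in A$ for all $r$ near $s$, then $w'(s)w(s)^{-1}\in P$.*

*Proof.* For $y\in Y$, let $A_y$ be its stabilizer in $A$, and put $D_y(a)=\min(1,\operatorname{dist}(a,A_y))$. The map $y\mapsto D_y$ is equivariant. It is Borel, because the sets $\{y:\operatorname{dist}(a,A_y)\le c\}$ are closed.

Its values lie in the compact space of $1$-Lipschitz functions $A\to[0,1]$. The group $G$ acts on this space by isometries of the metric
$$\sup_a\frac{|D(a)-D'(a)|}{1+\|a\|}.$$
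By Lemma 5.1, $A_{Z_h}$ is almost surely equal to a fixed subgroup $P$, normal in $G$. Since $h=\mathbb EZ_h$, the function $h$ factors through $G/P$.

For $x\in G$ and $k\ge0$, orthogonality of martingale increments gives
$$\int\mathbb E\sum_n|h(xX_nu)-h(xX_n)|^2\,d\mu^{*k}(u)\le k\|h\|_\infty^2 .$$
So, for $\mu^{*k}$-almost every $u$,
$$X_nu\cdot h\to Z_h\quad\text{almost surely}.\tag{5}$$

Suppose $u,u'$ satisfy (5) and $b=u'u^{-1}\in A$. The elements $b_n=X_nbX_n^{-1}$ are bounded, and $X_nu'\cdot h=b_n\cdot(X_nu\cdot h)$. Almost surely, every limit point of $(b_n)$ therefore fixes $Z_h$, and so lies in $P$. Hence $\operatorname{dist}(b,P)=\operatorname{dist}(b_n,P)\to0$, which gives $b\in P$.

Finally, choose $n_i$ with $s_i\in\operatorname{supp}\mu^{*n_i}$. Let the $r_i$ be independent with laws $\mu^{*n_i}$. Because the words are simple, the laws of $w(r)$ and $w'(r)$ are convolution powers of $\mu$. Thus $w'(r)w(r)^{-1}\in P$ for almost every $r$ near $s$. Every neighbourhood of $s$ has positive probability and $P$ is closed, so the same holds at $s$. ∎

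### 5.2 Lie groups

Let $\mathcal C$ be the class of Lie groups that satisfy (C2) and (C3) and have no discrete ICC quotient. It contains every Lie group satisfying (C1)–(C3).

For $G\in\mathcal C$, put $A=B(G)^\circ$. Let $G_1$ be the kernel of the conjugation action of $G$ on $G^\circ/A$. By connectedness, the commutators in (C3) lie in $A$. So $G/G_1$ is a torsion Lie group, and is therefore discrete. Thus $G_1$ is open, it contains $G^\circ$, and $G^\circ/A$ is abelian.

**Lemma 5.4.** *The class $\mathcal C$ is closed under quotients and closed subgroups.*

*Proof.* Condition (C2) is inherited in both cases, by the eigenvalue criterion in (F3). So is (C3), since $B(G)$ maps into $B(G/N)$, and $H\cap B(G)\subset B(H)$ for closed $H$. The absence of ICC quotients clearly passes to quotients.

Let $H\le G$ be closed. Let $\pi:H\to Q$ be a continuous surjection onto a discrete group with $B(Q)=\{e\}$. We must show that $Q$ is trivial.

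The map $\pi$ kills $H\cap B(G)$. By (F2), $G^\circ$ has polynomial growth, so $H\cap G^\circ$ is compactly generated. Hence $M=\pi(H\cap G^\circ)$ is a finitely generated abelian normal subgroup of $Q$.

By (C3), $Q$ acts on $M$ through a torsion subgroup of $\operatorname{Aut}(M)$. Such a subgroup is finite, so $M\subset B(Q)=\{e\}$. Therefore $Q$ is a quotient of a subgroup of $G/G^\circ$, and it is trivial by (F4). ∎

**Proposition 5.5.** *Every adapted measure on a group $G\in\mathcal C$ is Liouville.*

*Proof.* We use induction on $\dim G$. Dimension zero is (F4). Let $\dim G>0$, and suppose $h$ is a nonconstant uniformly continuous harmonic function.

By Lemma 5.2(b) and induction, $G$ has no nontrivial compact connected normal subgroup. So $A$ is a vector group by (F1). It has an invariant Euclidean norm by Lemma 2.1.

Let $P$ be given by Lemma 5.3. If $P\neq\{e\}$, then either $\dim G/P<\dim G$, or $G/P$ contains the nontrivial normal torus $\operatorname{span}(P)/P$. In both cases, induction and Lemma 5.2(b) show that $h$ is constant. Hence $P=\{e\}$.

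Put $R=\{xy^{-1}:x,y\in\Sigma\}\cap G^\circ$.

**Step 1: the closed normal subgroup $N$ generated by $R$ is $G^\circ$.** By (F4), $G/G^\circ$ contains no free subsemigroup of rank two. So for $x,y\in\Sigma$ there are $u,v\in\Sigma$ with $xu\equiv yv$ modulo $G^\circ$. By the definition of $R$, this congruence also holds modulo $N$.

It follows that $\Sigma\Sigma^{-1}N$ is a subgroup. It is dense, and it meets the open subgroup $G^\circ$ in the closed subgroup $N$. Thus $N=G^\circ$.

**Step 2: the closed subgroup $H_1$ generated by $\Sigma\cap G_1$ is $G_1$.** Let $x\in\Sigma$, and choose $m\ge1$ with $x^m\in G_1$. For $s\in\Sigma\cap G_1$,
$$xsx^{-1}=(xsx^{m-1})x^{-m}\in H_1 .$$
So $xH_1x^{-1}\subset H_1$, and equality holds because $x^m\in H_1$. Hence $H_1$ is normal in $G$.

Since $x^{-1}\in x^{m-1}H_1$, the set $\Sigma H_1$ is a subgroup. It is dense, and it meets the open subgroup $G_1$ in $H_1$. Thus $H_1=G_1$.

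**Step 3: exchanging two jumps.** Let $c=xy^{-1}\in R$ with $x,y\in\Sigma$. Let $z\in\Sigma$ satisfy $yz\in G_1$. Then
$$(xzy)(yzx)^{-1}=c\,(yz)\,c^{-1}(yz)^{-1}\in A .$$
Since $G^\circ$ and $G_1$ are open, the left side remains in $A$ when $(x,y,z)$ is perturbed. By Lemma 5.3 and $P=\{e\}$, the element $c$ commutes with $yz$.

Choose $m\ge1$ with $y^m\in G_1$, and take $z=y^{m-1}s$ with $s\in\Sigma\cap G_1$. Then $c$ commutes with every $y^ms$, including $y^m$ itself. So it commutes with $\Sigma\cap G_1$. By Step 2, $c$ lies in the centre of $G_1$, which is a closed normal subgroup of $G$. By Step 1, $G^\circ$ is central in $G_1$.

**Step 4: conclusion.** Now $G^\circ$ is abelian, and the adjoint representation of $G$ factors through the torsion group $G/G_1$. By Lemma 2.1 it has bounded orbits. The exponential map of $G^\circ$ is onto, so $G^\circ\subset B(G)$. This means that $A=G^\circ$.

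In particular, $A$ is open. Lemma 5.3, applied to the one-letter words $x$ and $y$, gives $R\subset P=\{e\}$. By Step 1, $G^\circ$ is trivial. This contradicts $\dim G>0$. ∎

### 5.3 End of the proof

Let $G$ satisfy (C1)–(C3), and let $\mu$ be any probability measure on $G$.

If $G$ is a Lie group, then $G_\mu\in\mathcal C$ by Lemma 5.4. So $\mu$ is Liouville on $G_\mu$ by Proposition 5.5.

If $G$ is compactly generated, it has polynomial growth by Theorem 2. By (F2), there is a compact normal subgroup $K$ such that $G/K$ is a Lie group. This quotient satisfies (C1), and it satisfies (C2) by (F3). It satisfies (C3) because $(G/K)^\circ=G^\circ K/K$.

The group $G_\mu/(G_\mu\cap K)$ is isomorphic to a closed subgroup of $G/K$, so it belongs to $\mathcal C$. The group $G_\mu$ is distal. Proposition 5.5 and Lemma 5.2(b) show that $\mu$ is Liouville on $G_\mu$. This proves Theorem 1. ∎

## 6. Two examples

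### Proof of Theorem 3

Let $M\in GL_4(\mathbb Z)$ be the companion matrix of $x^4-x^3-x^2-x+1$. This polynomial is irreducible, since it is irreducible modulo $2$. Its roots satisfy $x+x^{-1}=(1\pm\sqrt{13})/2$. So $\mathbb R^4=E\oplus E'$, where $M$ is conjugate to a rotation on the plane $E$ and is hyperbolic on the plane $E'$.

Put $K=\mathbb R^4/\mathbb Z^4$ and
$$G=(K\times E)\rtimes_\tau\mathbb Z,\qquad\tau(x,v)=(Mx+v,\;Mv).$$
The automorphism $\tau$ contracts a line in $K$. So $G$ is not distal, and it is not Choquet–Deny by Lemma 3.2.

Let $\mu$ be adapted, and let $h$ be harmonic and uniformly continuous. The quotient $G/K=E\rtimes\mathbb Z$ is Choquet–Deny by Theorem 1. By Lemma 5.2(a), $Z_h$ takes values in an orbit $Ky$, and $G=KH$ with $H=\operatorname{Stab}(y)$.

The groups $H\cap K$ and $H\cap G^\circ$ are normalized by $H$ and centralized by $K$. They are therefore normal in $G$. By irreducibility, $H\cap K$ is finite or equals $K$.

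Suppose it is finite. Since $G^\circ=K(H\cap G^\circ)$, the Lie algebra of $H\cap G^\circ$ is a $\tau$-invariant complement to $\mathbb R^4$ in $\mathbb R^4\oplus E$. It is thus the graph of a linear map $\phi:E\to\mathbb R^4$ with $\phi(Mv)=M\phi(v)+v$. Projecting onto $E$ along $E'$ gives
$$\phi_E\,M|_E-M|_E\,\phi_E=I_E .$$
The left side has trace $0$ and the right side has trace $2$, which is impossible.

Hence $K\subset H$. The orbit $Ky$ is a point, so $h$ is constant. ∎

### The hypothesis of Theorem 1 cannot be dropped

Let $G$ be the group of upper unitriangular $4\times4$ matrices over $\mathbb Q_p$. Nilpotent groups satisfy (C1) and are distal (see [RS2, §1]). Condition (C3) holds because $G^\circ$ is trivial.

A bounded polynomial map on $\mathbb Q_p^6$ is constant, so $B(G)$ is the centre of $G$. The quotient $G/B(G)$ is a distal $p$-adic Lie group whose adjoint representation has non-open kernel. The proof of Lemma 3.5(a) applies unchanged over $\mathbb Q_p$ and gives (S). Lemma 3.4 and distality give (E). By Proposition 3.3, $G$ is not Choquet–Deny, although it satisfies (C1)–(C3).
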